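\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\eps}{\epsilon}
\newcommand{\col}{\operatorname{col}}
\newcommand{\F}{\mathcal{F}}

\title{Approximation Algorithms for Label Cover Below the Cube Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Min-Rep} and \emph{Max-Rep} are the minimization and maximization forms of Label Cover with arbitrary constraints. They are the starting point of many hardness results, including those for spanners, Steiner networks and hopsets. On worst-case instances with $N$ labels, the best approximation ratio known for either problem has been roughly $N^{1/3}$ since 2009.

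We break this barrier for both. For every constant $\eps>0$ we give polynomial-time algorithms with ratio $O(N^{1/(3+\sqrt7)+\eps})$ for Min-Rep and $O(N^{1/(2+\sqrt3)+\eps})$ for Max-Rep and Max 2-CSP. The exponents are about $0.1771$ and $0.2679$, and the log-density framework suggests limits of about $0.1716$ and $0.25$. Both algorithms come from one structural theorem. The same theorem gives an $O(n^\eps)$-approximation for maximizing an $n$-variate form of constant degree with nonnegative coefficients over the unit sphere.
\end{abstract}

\section{Introduction}

An instance of Label Cover is a bipartite graph whose $N$ vertices, called \emph{labels}, are partitioned into \emph{groups}. Two groups joined by at least one edge form a \emph{superedge}, and a set of labels \emph{covers} the superedge if it contains both ends of such an edge. Min-Rep asks for the fewest labels that cover every superedge. Max-Rep asks to cover as many superedges as possible with one label per group; it is the bipartite case of Max 2-CSP.

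These problems are best known as sources of hardness. Kortsarz~\cite{Kor01} introduced Min-Rep to prove that spanners are hard to approximate. Reductions of the same kind apply to other spanner problems~\cite{EP07}, to Directed Steiner Network~\cite{DK99}, and to hopsets and shortcut sets~\cite{DKN25}, and an online form of Min-Rep is behind the recent lower bound of~\cite{HLMT26}. How much hardness such reductions can deliver depends on how well Label Cover itself can be approximated.

The first algorithms had ratio about $\sqrt N$~\cite{Pel07,EP07}. Charikar, Hajiaghayi and Karloff~\cite{CHK11} then obtained $O(N^{1/3}\log^{2/3}N)$ for Min-Rep and $O(N^{1/3})$ for Max-Rep. Later algorithms do better, but they assume either satisfiable projection constraints or a random constraint graph~\cite{MM17,CMMV17}. To our knowledge, it has remained open whether the exponent $1/3$ can be lowered for either problem on general instances. We show that it can be lowered for both.

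\subsection{Our Results and Techniques}

Table~\ref{tab:results} compares our results with earlier work. Throughout, $\eps>0$ is an arbitrarily small constant, and the degree of the polynomial running time depends on it.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|c|}
\hline
\textbf{Problem} & \textbf{Previous ratio} & \textbf{New ratio} & \textbf{Theorem}\\ \hline
Min-Rep & $\widetilde O(N^{1/3})$ \cite{CHK11} & $O(N^{0.1772})$ & \ref{thm:min}\\ \hline
Minimum Rainbow Subgraph & $\widetilde O(N^{1/3})$ \cite{TV17} & $O(N^{0.1772})$ & \ref{thm:min}\\ \hline
Max-Rep, Max 2-CSP & $O(N^{1/3})$ \cite{CHK11} & $O(N^{0.2680})$ & \ref{thm:max}\\ \hline
Nonnegative forms of degree $d$ & $O(n^{d/4-1/2})$ \cite{BGGLT17} & $O(n^{\eps})$ & \ref{thm:tensor}\\ \hline
\end{tabular}
\caption{Worst-case approximation ratios in polynomial time.}
\label{tab:results}
\end{table}

\subsubsection{Label Cover}

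Our algorithm for Min-Rep also solves the more general Minimum Rainbow Subgraph problem, which asks for the fewest vertices of an edge-colored graph that induce every color.

\begin{theorem}\label{thm:min}
Min-Rep and Minimum Rainbow Subgraph have a randomized polynomial-time algorithm whose approximation ratio is $O(N^{1/(3+\sqrt7)+\eps})$ with high probability.
\end{theorem}

\begin{theorem}\label{thm:max}
Max-Rep has a deterministic polynomial-time algorithm with approximation ratio $O(N^{1/(2+\sqrt3)+\eps})$.
\end{theorem}

Theorem~\ref{thm:max} assumes nothing about satisfiability or the shape of the constraints. We do not prove that either exponent is optimal. The conjectured optimal exponents for the uncolored analogues, Smallest $m$-Edge Subgraph and Densest $k$-Subgraph, are $1/(3+\sqrt8)\approx0.1716$ and $1/4$~\cite{CDK12,BCCFV10}. Whether those values can be reached for Label Cover remains open.

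\paragraph{Technical Overview.}
Our approach has some resemblance to the method that Dinitz, Koranteng and Nazari~\cite{DKN25} use for hopsets. They take several elementary algorithms and bound each one in terms of the size of the optimum and the size of a local neighborhood, instead of the input size alone. They then show that the algorithms cannot all do badly at once. One of their algorithms picks a junction and serves the demands routed through it, and another samples at random when neighborhoods are large. They use Min-Rep only to prove hardness. Our approach to Min-Rep itself has three main ingredients.

First, a single trade-off among elementary algorithms is what already gives $N^{1/3}$ in~\cite{CHK11}. We therefore iterate a junction step, and let the trade-off decide when to take it. Let $W$ be the edge set of an unknown optimum. We score a known edge set $L$, which plays the role of a neighborhood, by $|W\cap L|/|L|^{\lambda}$ for a parameter $\lambda\in(0,1)$. A junction step treats all labels on one side of $L$ as junctions and adds the edges through them. If this does not raise the score, we learn an inequality between the degrees of $W$ and the degrees of $L$.

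Second, no single $\lambda$ suits a worst-case instance. We keep a nested chain of neighborhoods, one for each $\lambda$ in a grid, and perform each junction step inside the next larger neighborhood. This local search stops after a constant number of steps, each described by $O(\log N)$ bits. So we can enumerate all its runs without knowing $W$. At the end, the logarithm of the degree of $W$ is essentially at most the average of the logarithms of the degrees along the chain (Theorem~\ref{thm:chain}).

Third, a dense neighborhood may cover few superedges, and its two sides may have very different degrees. We sample labels at every level of the chain, and use the part of $W$ inside that level to certify that many superedges are covered. A final trade-off among the levels (Lemma~\ref{lem:tradeoff}) gives the two exponents.

\subsubsection{Nonnegative Tensors}

If the objective is a product of powers of set sizes, the final trade-off loses nothing. For a tensor $T$ of order $d$ and dimension $n$, and $p_1,\dots,p_d\in[1,\infty]$, let $\|T\|$ be the maximum of $T(u^1,\dots,u^d)$ subject to $\|u^i\|_{p_i}\le1$ for all $i$.

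\begin{theorem}\label{thm:tensor}
For fixed $d$ and $p_1,\dots,p_d$, there is a deterministic polynomial-time $O(n^\eps)$-approximation for $\|T\|$ when $T$ has nonnegative entries. In particular, this ratio is achievable for the $p\to q$ norm of a nonnegative matrix, and for maximizing a degree-$d$ form with nonnegative coefficients over the unit sphere.
\end{theorem}

\subsection{Related Work}

For satisfiable instances with projection constraints, Manurangsi and Moshkovitz~\cite{MM17} obtained ratio $O(N^{1/4})$. Chlamt\'a\v{c}, Manurangsi, Moshkovitz and Vijayaraghavan~\cite{CMMV17} improved this to about $N^{0.233}$, which is better than Theorem~\ref{thm:max} on that class. Their paper is the closest to ours. It identifies $N^{1/4}$ as the log-density threshold of general 2-CSPs and attains it, up to $N^\eps$, on semi-random instances.

The log-density framework is due to Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan~\cite{BCCFV10}, and was extended to minimization problems in~\cite{CDK12,CDM17}. Those algorithms guess constantly many vertices of the optimum, and then expand and intersect neighborhoods in a fixed ``caterpillar'' pattern. Our basic operations are of the same kind. The difference is that the pattern is chosen by a local search over all scales at once.

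Two ingredients come from outside approximation algorithms. The partition into nearly regular sets in Lemma~\ref{lem:regular} is a version of a result of Alon, Newman, Shen, Tardos and Vereshchagin~\cite{ANSTV07}. The chain is modeled on Harder--Narasimhan filtrations~\cite{HN75}, and on Valdimarsson's theorem~\cite{Val10} that the Brascamp--Lieb dimension conditions need only be checked on sums and intersections of kernels. Our proofs do not rely on these results.

For forms with nonnegative coefficients, Barak, Kelner and Steurer~\cite{BKS14} gave an additive approximation. The best multiplicative ratio we know of is that of Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani~\cite{BGGLT17}.

\section{Preliminaries}

All graphs are simple, $N$ is the number of vertices, and $\opt$ is the optimal value.

\begin{definition}[Min-Rep and Max-Rep]
The input is a bipartite graph $(A,B,E)$ together with a partition of $A$ and a partition of $B$ into groups. In Min-Rep we seek a smallest $S\subseteq A\cup B$ that covers all superedges. In Max-Rep we seek an \emph{assignment}, meaning a set $S$ with at most one label from each group, that covers the most superedges.
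\end{definition}

\begin{definition}[Minimum Rainbow Subgraph]
The input is a graph in which each edge has one color. We seek a smallest vertex set that induces an edge of every color that occurs.
\end{definition}

Coloring each edge by its superedge turns Min-Rep into Minimum Rainbow Subgraph. In the latter problem we may assume that the graph is bipartite. To see this, orient the edges arbitrarily and split each vertex into a left copy for its outgoing edges and a right copy for its incoming edges. This doubles $N$ and at most doubles $\opt$, and solutions project back without growing. Max 2-CSP with at most one constraint per pair of variables reduces to Max-Rep by splitting the variables into two sides at random. This loses a factor $2$ in expectation, and $N$ is the number of variable--value pairs.

We write $\lg$ for the logarithm \emph{to base $N$}. We assume that $N$ is large in terms of $\eps$ and the other constants, since instances of bounded size have trivial constant-factor approximations. It is enough to prove each theorem with $O(\eps)$ in place of $\eps$.

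Let $r$ be a constant, let $X$ be a set of at most $N^r$ elements, and let $\pi_1,\dots,\pi_r$ be explicitly given maps on $X$. An \emph{$i$-fiber} of $L\subseteq X$ is a nonempty set of the form $L\cap\pi_i^{-1}(v)$, and $d_i(L)$ is the size of the largest $i$-fiber. For example, if $X$ is a set of edges and $\pi_i$ returns the left endpoint, then $d_i(L)$ is the maximum left degree. Put
\[
 h=1+\lceil r\log_2N\rceil,\qquad \Lambda=4rh^{r+1},
\]
so that $\lg\Lambda=o(1)$.

\begin{definition}[Regular Set]
A nonempty set $L\subseteq X$ is \emph{regular} if, for every $i$, each $i$-fiber of $L$ has at least $d_i(L)/\Lambda$ elements.
\end{definition}

Singletons are regular, and every regular set satisfies
\begin{equation}\label{eq:proj}
 \frac{|L|}{d_i(L)}\le|\pi_i(L)|\le\Lambda\,\frac{|L|}{d_i(L)}.
\end{equation}

\begin{lemma}\label{lem:regular}
Every nonempty $L\subseteq X$ can be partitioned into at most $\Lambda$ regular sets in deterministic polynomial time.
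\end{lemma}
\begin{proof}
Classify each element of $L$ by the sizes of its $r$ fibers in $L$, rounded down to powers of two. Some class $C$ has $|C|\ge|L|/h^r$. Let $D_1,\dots,D_r$ be its rounded sizes, and note that $|\pi_i(C)|\le|L|/D_i$.

While $C$ has an $i$-fiber with fewer than $D_i/(2rh^r)$ elements, for some $i$, delete that fiber from $C$. Each value of each $\pi_i$ causes at most one deletion, so at most $|L|/(2h^r)$ elements are deleted. The surviving set has at least $|L|/(2h^r)$ elements. Its $i$-fibers have sizes between $D_i/(2rh^r)$ and $2D_i$, so it is regular.

Remove this set from $L$ and repeat. After $2h^{r+1}\le\Lambda$ rounds, at most $N^re^{-h}<1$ elements remain.
\end{proof}

We call the sets produced by this procedure the \emph{parts} of $L$. Suppose that $\emptyset\ne W\subseteq L$. To \emph{regularize} the pair $(L,W)$, take the part $L'$ of $L$ that contains the most elements of $W$, and then take the largest part $W'$ of $W\cap L'$. Both sets are regular, $W'\subseteq L'$, and $|W'|\ge|W|/\Lambda^2$.

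\section{Nested Neighborhoods}

This section proves the structural theorem behind all of our algorithms. We keep the setting $X,\pi_1,\dots,\pi_r$, and fix
\[
 J=\lceil 2r/\eps\rceil,\qquad \lambda_k=\frac{k}{J+1}\quad(0\le k\le J).
\]

\begin{definition}[Chain]
A \emph{chain} consists of regular sets $L_0\supseteq\dots\supseteq L_J$ and $W_0\supseteq\dots\supseteq W_J$ with $W_j\subseteq L_j$ for all $j$ and $|L_J|=1$. The pair $(L_j,W_j)$ is \emph{level $j$}. We write
\[
 \ell_j=\lg|L_j|,\qquad w_j=\lg|W_j|,\qquad \delta^i_j=\lg d_i(L_j),\qquad s^i_j=\lg d_i(W_j).
\]
\end{definition}

All of these numbers lie in $[0,r]$, are nonincreasing in $j$, and vanish at $j=J$. Our algorithms see only the sets $L_j$. The sets $W_j$ are pieces of an optimum and appear only in the analysis.

\begin{theorem}\label{thm:chain}
Given $X$ and $\pi_1,\dots,\pi_r$, one can compute in deterministic polynomial time a family $\F$ of regular sets with the following property. For every nonempty $W\subseteq X$ there is a chain with all $L_j\in\F$, with $W_0\subseteq W$ and $|W_0|\ge|W|/\Lambda^2$, such that for all $i$ and all $0\le j\le j'\le J$,
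\begin{align}
 w_j&\ge\sum_{k>j}\lambda_k(\ell_{k-1}-\ell_k)-\eps,\label{eq:size}\\
 s^i_j-s^i_{j'}&\le\sum_{j<k\le j'}\lambda_k(\delta^i_{k-1}-\delta^i_k)+\eps.\label{eq:degree}
\end{align}
\end{theorem}

\subsection{Improving a Chain}

Let $\eta=\eps/(2J)$. The \emph{score} of level $k$ is $\Psi_k=w_k-\lambda_k\ell_k$, which lies in $[-r,r]$. We have two ways to raise a score. The first enlarges a neighborhood.

\begin{lemma}[Junction Step]\label{lem:junction}
Suppose that $1\le k\le J-1$ and that, for some $i$,
\[
 s^i_{k-1}-s^i_k>\lambda_k(\delta^i_{k-1}-\delta^i_k)+\eta .
\]
Then there is a chain with the same levels $0,\dots,k-1$ in which $\Psi_k$ is larger by at least $\eta/2$. Its sets $L_j$ can be computed from the old sets $L_j$, given $k$, $i$, an index in $[\Lambda]$ and an element of $X$.
\end{lemma}
\begin{proof}
Use the values in $\pi_i(L_k)$ as junctions, and collect everything in level $k-1$ that passes through them:
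\[
 \widehat L=\{x\in L_{k-1}:\pi_i(x)\in\pi_i(L_k)\},\qquad \widehat W=W_{k-1}\cap\widehat L .
\]
By~\eqref{eq:proj},
\[
 |\widehat L|\le|\pi_i(L_k)|\,d_i(L_{k-1})\le\Lambda\,|L_k|\,\frac{d_i(L_{k-1})}{d_i(L_k)} .
\]
Since $W_k\subseteq W_{k-1}\cap L_k$, each value in $\pi_i(W_k)$ has an $i$-fiber in $W_{k-1}$, and $\widehat W$ contains that whole fiber. As $W_{k-1}$ is regular,
\[
 |\widehat W|\ge|\pi_i(W_k)|\,\frac{d_i(W_{k-1})}{\Lambda}\ge\frac{|W_k|}{\Lambda}\cdot\frac{d_i(W_{k-1})}{d_i(W_k)} .
\]
Regularize $(\widehat L,\widehat W)$, and make the resulting pair $(L',W')$ the new level $k$. Pick any $x\in W'$ and set all later levels to $(\{x\},\{x\})$. This is a chain, and $\Psi_k$ has grown by at least
\[
 (s^i_{k-1}-s^i_k)-\lambda_k(\delta^i_{k-1}-\delta^i_k)-4\lg\Lambda\ \ge\ \eta/2 .
\]
The set $\widehat L$ depends only on $L_{k-1}$, $L_k$ and $i$, and $L'$ is one of its at most $\Lambda$ parts.
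\end{proof}

The second way shrinks a neighborhood.

\begin{lemma}[Restriction Step]\label{lem:restriction}
Suppose that $2\le k\le J$ and
\[
 w_{k-1}-w_k<\lambda_{k-1}(\ell_{k-1}-\ell_k)-\eta .
\]
Then replacing level $k-1$ by a copy of level $k$ gives a chain in which $\Psi_{k-1}$ is larger by at least $\eta$.
\end{lemma}
\begin{proof}
The sets remain regular and nested. The new score is $w_k-\lambda_{k-1}\ell_k$, which by assumption exceeds $w_{k-1}-\lambda_{k-1}\ell_{k-1}+\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}

\begin{proof}
Fix $W$. Obtain level $0$ by regularizing $(X,W)$, and set all other levels to $(\{x\},\{x\})$ for some $x\in W_0$. Apply Lemmas~\ref{lem:junction} and~\ref{lem:restriction} for as long as either applies. Level $0$ never changes. Each step raises one of $\Psi_1,\dots,\Psi_{J-1}$ by at least $\eta/2$ and leaves the earlier ones fixed. So the integer vector
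\[
 \bigl(\lfloor2\Psi_1/\eta\rfloor,\dots,\lfloor2\Psi_{J-1}/\eta\rfloor\bigr)
\]
strictly increases in lexicographic order. The process therefore stops after at most $R=(4r/\eta+2)^J$ steps, and $R$ is a constant.

In the final chain we have $w_{k-1}-w_k\ge\lambda_{k-1}(\ell_{k-1}-\ell_k)-\eta$ for all $1\le k\le J$. For $k=1$ this holds because $\lambda_0=0$, and otherwise because Lemma~\ref{lem:restriction} does not apply. Sum over $k>j$, and use $\lambda_k-\lambda_{k-1}=1/(J+1)$. This gives~\eqref{eq:size} with an error of at most $J\eta+r/(J+1)\le\eps$.

Similarly, $s^i_{k-1}-s^i_k\le\lambda_k(\delta^i_{k-1}-\delta^i_k)+\eta$ for $1\le k<J$, because Lemma~\ref{lem:junction} does not apply. For $k=J$ we have
\[
 s^i_{J-1}-s^i_J\le\delta^i_{J-1}\le\lambda_J(\delta^i_{J-1}-\delta^i_J)+\frac r{J+1}.
\]
Summing over $j<k\le j'$ gives~\eqref{eq:degree}, with the same bound on the error.

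It remains to compute $\F$ without knowing $W$. There are at most $\Lambda|X|$ possibilities for the initial sequence $(L_0,\dots,L_J)$. Given the current sequence, one step can lead to at most $Jr\Lambda|X|+J$ sequences, and we can compute all of them. We explore this tree of possibilities to depth $R$, and put every set $L_j$ that occurs into $\F$. The tree has polynomial size, and it contains the run above for every $W$.
\end{proof}

\section{Approximation Algorithms for Label Cover}

We now apply Theorem~\ref{thm:chain} to a set $X$ of edges of a bipartite graph $(A,B,E)$. The maps will always include the endpoint maps $\pi_A$ and $\pi_B$, and we write $d_A,\delta^A,s^A$ and $d_B,\delta^B,s^B$ for their degrees. We first show that some level of the chain has good parameters. We then round that level in two ways, one for each problem.

\subsection{Trade-Offs Between Levels}

Fix a chain from Theorem~\ref{thm:chain}. The \emph{sparsity} of level $j$ is
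\[
 \mu_j=\lg\frac{|\pi_A(L_j)|\,|\pi_B(L_j)|}{|L_j|}.
\]
We have $\mu_J=0$, and $\mu_j\ge0$ because the graph is simple. Define
\[
 P_j=\sum_{k=1}^{j}\lambda_k(\delta^A_{k-1}-\delta^A_k),\qquad
 Q_j=\sum_{k=1}^{j}\lambda_k(\delta^B_{k-1}-\delta^B_k),\qquad
 Z_j=\sum_{k=j+1}^{J}(1-\lambda_k)(\mu_{k-1}-\mu_k).
\]
The sequences $P_j$ and $Q_j$ are nondecreasing and start at $0$. They bound how much degree the optimum loses on the way down to level $j$. The number $Z_j$ will bound the loss from choosing labels at random in that level.

\begin{lemma}\label{lem:profile}
For every $j$:
\begin{enumerate}[(a)]
\item $s^A_0-P_j-\eps\le s^A_j\le P_J-P_j+\eps$, and $s^B_0-Q_j-\eps\le s^B_j\le Q_J-Q_j+\eps$;
\item $w_j-\mu_j\ge(P_J-P_j)+(Q_J-Q_j)-Z_j-2\eps$;
\item $\mu_0+\max\{\delta^A_0,\delta^B_0\}\le1+\eps$.
\end{enumerate}
In particular, $P_J\ge s_0^A-\eps$ and $Q_J\ge s_0^B-\eps$.
\end{lemma}
\begin{proof}
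Part (a) is~\eqref{eq:degree} for the index pairs $(0,j)$ and $(j,J)$. By~\eqref{eq:proj}, $\ell_k=\mu_k+\delta^A_k+\delta^B_k+o(1)$ for each $k$. Substituting this into~\eqref{eq:size} and subtracting $\mu_j=\sum_{k>j}(\mu_{k-1}-\mu_k)$ gives (b). Finally, \eqref{eq:proj} gives $\mu_0+\delta^A_0=\lg|\pi_B(L_0)|+o(1)\le1+o(1)$, and likewise with the sides exchanged.
\end{proof}

The next lemma says that if every level were bad, the graph would need more than $N$ vertices.

\begin{lemma}\label{lem:tradeoff}
Let $c_1=1/(3+\sqrt7)+\eps$ and $c_2=1/(2+\sqrt3)+\eps$.
\begin{enumerate}[(i)]
\item If $P_J,Q_J>c_1$, then some $j$ has $\max\{P_j,\;Q_j,\;(P_j+Q_j+Z_j)/2\}\le c_1$.
\item If $P_J,Q_J>c_2$, then some $j$ has $\max\{P_j,Q_j\}+Z_j\le c_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be $c_1$ or $c_2$ as appropriate. For $1\le k\le J$ put
\[
 \tau_k=\frac1{\lambda_k}-1,\qquad \theta_k=\frac1{1-\lambda_k}=1+\frac1{\tau_k},
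\]
and put $\theta_0=0$. The $\tau_k$ are positive and decreasing, and the $\theta_k$ are increasing.

\emph{A lower bound on the degrees.} For $y\in[0,c)$, let $k_A(y)$ be the first $k$ with $P_k>y$, and let $f_A(y)=\tau_{k_A(y)}$. Define $k_B$ and $f_B$ from $Q$ in the same way. Both $f_A$ and $f_B$ are positive and nonincreasing. Let $Y=\max\{\int_0^cf_A,\int_0^cf_B\}$. We have
\[
 \delta^A_0=\sum_{k=1}^J(P_k-P_{k-1})(1+\tau_k)\ge\int_0^c(1+f_A),
\]
and similarly for $B$. So Lemma~\ref{lem:profile}(c) gives
\begin{equation}\label{eq:budget}
 \mu_0+c+Y\le1+\eps .
\end{equation}

\emph{A lower bound on the sparsity.} Let $t\ge1$ be the first index with $\max\{P_t,Q_t\}>c$. By symmetry assume $Q_t>c$, so that $k_B(y)\le t$ for all $y$. Summation by parts, together with $\mu_k\ge0$ and $\mu_J=0$, gives
\[
 Z_{t-1}=(1-\lambda_t)\mu_{t-1}-\sum_{k=t}^{J-1}(\lambda_{k+1}-\lambda_k)\mu_k\le\frac{\mu_{t-1}}{\theta_t}.
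\]
Since $\mu_{k-1}-\mu_k=\theta_k(Z_{k-1}-Z_k)$, it follows that
\begin{equation}\label{eq:mu}
 \mu_0\ge\sum_{k=1}^{t-1}\theta_k(Z_{k-1}-Z_k)+\theta_tZ_{t-1}=\sum_{k=1}^t(\theta_k-\theta_{k-1})Z_{k-1}.
\end{equation}
For $k\le t$, the number $c-P_{k-1}$ is the measure of $\{y\in[0,c):k_A(y)\ge k\}$. Hence
\begin{equation}\label{eq:layer}
 \sum_{k=1}^t(\theta_k-\theta_{k-1})(c-P_{k-1})=\int_0^c\theta_{\min\{t,k_A(y)\}}\,dy .
\end{equation}
The same identity holds for $Q$ with $k_B$, and for $\max\{P,Q\}$ with $\min\{k_A,k_B\}$.

\emph{Part (i).} Suppose that no $j$ works. Then $Z_j>(c-P_j)+(c-Q_j)$ for all $j<t$. Let $v=P_{t-1}\in[0,c]$, so that $k_A(y)<t$ exactly when $y<v$. By~\eqref{eq:mu} and~\eqref{eq:layer},
\[
 \mu_0\ge2c+\int_0^c\frac1{f_B}+\int_0^v\frac1{f_A}+\frac{c-v}{\tau_t}.
\]
By Cauchy--Schwarz, the two integrals are at least $c^2/Y$ and $v^2/Y$. Also $f_B\ge\tau_t$ everywhere, so $\tau_t\le Y/c$. Therefore
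\[
 \mu_0\ge2c+\frac{c^2+v^2+c(c-v)}{Y}\ge2c+\frac{7c^2}{4Y}.
\]
Then $\mu_0+c+Y\ge3c+Y+7c^2/(4Y)\ge(3+\sqrt7)c>1+\eps$, which contradicts~\eqref{eq:budget}.

\emph{Part (ii).} Suppose that no $j$ works. Then $Z_j>c-\max\{P_j,Q_j\}$ for all $j$. By~\eqref{eq:mu} and~\eqref{eq:layer},
\[
 \mu_0\ge c+\int_0^c\frac1{\max\{f_A,f_B\}}=c+\int_I\frac1{f_A}+\int_{I'}\frac1{f_B},
\]
where $I=\{y:f_A(y)\ge f_B(y)\}$ and $I'=[0,c)\setminus I$. Let $a$ be the measure of $I$. Using Cauchy--Schwarz for $z\in I$ and the monotonicity of $f_A$ for $z\in I'$, we get
\[
 Y\int_I\frac1{f_A}\ \ge\ \int_I\int_0^c\frac{f_A(z)}{f_A(y)}\,dz\,dy\ \ge\ a^2+\operatorname{area}\{(y,z)\in I\times I':z<y\}.
\]
In the same way, $Y\int_{I'}1/f_B\ge(c-a)^2+\operatorname{area}\{(y,z)\in I'\times I:z<y\}$. The two areas add up to $a(c-a)$. Hence
\[
 \mu_0\ge c+\frac{a^2+(c-a)^2+a(c-a)}{Y}\ge c+\frac{3c^2}{4Y}.
\]
Then $\mu_0+c+Y\ge(2+\sqrt3)c>1+\eps$, which again contradicts~\eqref{eq:budget}.
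\end{proof}

\subsection{Sampling Algorithm for Min-Rep}

Consider a bipartite instance of Minimum Rainbow Subgraph with coloring $\chi$. We use $r=5$ maps: $\pi_A$, $\pi_B$, $\chi$, $(\chi,\pi_A)$ and $(\chi,\pi_B)$. For a vertex set $S$, let $\col(S)$ be the number of colors on the edges of $X$ induced by $S$. The \emph{gain} of a nonempty $S$ is $\col(S)/|S|$.

Let $L$ be regular, and let $\sigma$ be an integer with $1\le\sigma\le\min\{|\pi_A(L)|,|\pi_B(L)|\}$. An \emph{$(L,\sigma)$-sample} contains each vertex of $\pi_A(L)$ with probability $\rho_A=\sigma/|\pi_A(L)|$ and each vertex of $\pi_B(L)$ with probability $\rho_B=\sigma/|\pi_B(L)|$, all independently. Its expected size is $2\sigma$.

\begin{lemma}\label{lem:sample}
Suppose that the edges of $W_j$ have distinct colors. Then for some $\sigma$, an $(L_j,\sigma)$-sample $S$ satisfies
\[
 \frac{\E[\col(S)]}{\E[|S|]}\ge\frac1{16\Lambda^3}\,N^{\min\{s^A_j,\ s^B_j,\ (w_j-\mu_j)/2\}} .
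\]
\end{lemma}
\begin{proof}
We drop the index $j$. Let $\Delta$, $\Delta_A$ and $\Delta_B$ be the largest fiber sizes of $L$ under $\chi$, $(\chi,\pi_A)$ and $(\chi,\pi_B)$. Fix a color, and let $U$ be the number of edges of $L$ with that color that $S$ induces. Two such edges are equal, share only the left end, share only the right end, or are disjoint. So
\[
 \E[U^2]\le\E[U]\,(1+\Delta_A\rho_B+\Delta_B\rho_A+\Delta\rho_A\rho_B).
\]
Apply $\Pr[U>0]\ge\E[U]^2/\E[U^2]$ and sum over the colors of $L$. This gives
\begin{equation}\label{eq:colors}
 \E[\col(S)]\ge\frac14\min\Bigl\{|L|\rho_A\rho_B,\ \frac{|L|\rho_A}{\Delta_A},\ \frac{|L|\rho_B}{\Delta_B},\ \frac{|L|}{\Delta}\Bigr\}.
\end{equation}

The first term equals $\sigma^2N^{-\mu}$. For the second, consider a left vertex of maximum degree in $W$. It sees at least $N^{s^A}$ colors, and by regularity it has at least $\Delta_A/\Lambda$ edges of $L$ in each of them. With~\eqref{eq:proj} we get
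\[
 \frac{|L|}{|\pi_A(L)|}\ge\frac{d_A(L)}{\Lambda}\ge\frac{N^{s^A}\Delta_A}{\Lambda^2},
\]
so the second term is at least $\sigma N^{s^A}/\Lambda^2$. The third term is symmetric. Each of the $N^w$ colors of $W$ has at least $\Delta/\Lambda$ edges in $L$, so the fourth term is at least $N^w/\Lambda$. Dividing~\eqref{eq:colors} by $2\sigma$, we obtain
\[
 \frac{\E[\col(S)]}{\E[|S|]}\ge\frac1{8\Lambda^2}\min\{\sigma N^{-\mu},\ N^{s^A},\ N^{s^B},\ N^w/\sigma\}.
\]

Choose $\sigma=\min\{|\pi_A(L)|,\,|\pi_B(L)|,\,\lceil N^{(w+\mu)/2}\rceil\}$. Then $N^w/\sigma\ge N^{(w-\mu)/2}/2$. If $\sigma=|\pi_A(L)|$, then $\sigma N^{-\mu}=|L|/|\pi_B(L)|\ge d_B(L)/\Lambda\ge N^{s^B}/\Lambda$. The case $\sigma=|\pi_B(L)|$ is symmetric. In the remaining case, $\sigma N^{-\mu}\ge N^{(w-\mu)/2}$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:min}}

\begin{proof}
The algorithm repeats the following round until all colors are covered.
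\begin{enumerate}
\item Let $X$ be the set of edges whose colors are not yet covered, and compute the family $\F$.
\item For every $L\in\F$ and every admissible $\sigma$, draw $N^3$ independent $(L,\sigma)$-samples. The candidates are the nonempty samples and the pair of endpoints of one edge of $X$.
\item Add a candidate of largest gain to the solution.
\end{enumerate}
The single edge has gain $1/2$, so every round covers a new color. There are thus at most $N^2$ rounds, and the output is feasible.

Consider a round with $K$ uncovered colors. Let $W$ contain, for each of them, one edge induced by a fixed optimal solution. Take the chain for $W$, and let $s=\min\{s^A_0,s^B_0\}$. The set $W_0$ has at least $K/\Lambda^2$ edges on at most $\opt$ vertices, so $N^s\ge K/(\Lambda^2\opt)$. We claim that the round achieves gain at least
\[
 \gamma=N^{s-c_1-3\eps}
\]
with probability at least $1-e^{-N}$.

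If $\gamma\le1/2$, the single edge is enough. Otherwise $s>c_1+\eps$, so $P_J,Q_J>c_1$ by Lemma~\ref{lem:profile}. Let $j$ be the level given by Lemma~\ref{lem:tradeoff}(i). By Lemma~\ref{lem:profile},
\[
 s^A_j,\ s^B_j\ge s-c_1-\eps,\qquad
 \frac{w_j-\mu_j}{2}\ge s-\frac{P_j+Q_j+Z_j}{2}-2\eps\ge s-c_1-2\eps .
\]
So Lemma~\ref{lem:sample} gives a $\sigma$ with $\E[\col(S)]\ge2\gamma\,\E[|S|]$, and hence $\E[\col(S)-\gamma|S|]\ge2\sigma\gamma\ge1$. Since $\col(S)\le N^2$, a sample has $\col(S)>\gamma|S|$ with probability at least $N^{-2}$. We draw $N^3$ samples, which proves the claim.

With high probability the claim holds in every round. A round whose chosen set covers $K'$ of the $K$ remaining colors then adds at most
\[
 K'/\gamma\le N^{c_1+4\eps}\,\opt\cdot K'/K
\]
vertices. The fractions $K'/K$ sum to at most $1+1/2+\dots+1/N^2=O(\log N)$ over all rounds. The total is therefore $O(N^{1/(3+\sqrt7)+6\eps})\cdot\opt$.
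\end{proof}

\subsection{Random Assignment Algorithm for Max-Rep}

Here we use $r=4$ maps: the two endpoints of an edge and their two groups. The \emph{value} of an assignment is the number of edges it induces, which is also the number of superedges it covers. We first find an assignment whose value is large compared with the number of groups it uses on each side.

\begin{lemma}\label{lem:assign}
Given $X\subseteq E$, one can compute in deterministic polynomial time a list of nonempty assignments, using only endpoints of edges of $X$, with the following property. Let $W\subseteq X$ be a nonempty set of edges induced by some assignment, and take its chain. Then some listed assignment has value $z$ and uses $g_A$ left groups and $g_B$ right groups, where
\[
 z/g_A\ge N^{s^A_0-c_2-5\eps}\qquad\text{and}\qquad z/g_B\ge N^{s^B_0-c_2-5\eps}.
\]
\end{lemma}
\begin{proof}
We list two kinds of assignments. The first kind is a \emph{star}: an endpoint $v$ of an edge of $X$, together with one $X$-neighbor of $v$ from every group that contains one.

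The second kind comes from a set $L\in\F$. Suppose that $L$ meets $g_A$ left groups and $g_B$ right groups. By~\eqref{eq:proj} and regularity, a left group meets at most $\Lambda|L|/g_A$ edges of $L$, while each label in $\pi_A(L)$ meets at least $|L|/(\Lambda|\pi_A(L)|)$ of them. So a left group contains at most $\Lambda^2|\pi_A(L)|/g_A$ labels of $\pi_A(L)$, and the same holds on the right. In each group met by $L$, choose one of these labels uniformly and independently. The expected value is at least
\begin{equation}\label{eq:value}
 |L|\cdot\frac{g_A}{\Lambda^2|\pi_A(L)|}\cdot\frac{g_B}{\Lambda^2|\pi_B(L)|}.
\end{equation}
We find an assignment with at least this value by the method of conditional expectations, and list it.

Now fix $W$ and its chain. If $Q_J\le c_2$, then $s_0^B\le c_2+\eps$. The star at a left label of maximum degree in $W_0$ has $g_A=1$ and $z=g_B\ge N^{s^A_0}$, so it satisfies both inequalities. The case $P_J\le c_2$ is symmetric.

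Otherwise let $j$ be the level given by Lemma~\ref{lem:tradeoff}(ii), and take the assignment listed for $L_j$. The edges of $W_j$ use at most one label per group, so $g_B\ge|\pi_B(W_j)|\ge N^{w_j-s^B_j}$. By~\eqref{eq:value} and Lemma~\ref{lem:profile},
\begin{align*}
 \lg(z/g_A)&\ge w_j-\mu_j-s^B_j-4\lg\Lambda\\
 &\ge P_J-P_j-Z_j-4\eps\\
 &\ge s^A_0-c_2-5\eps .
\end{align*}
The bound on $z/g_B$ is symmetric.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:max}}

\begin{proof}
Assume $E\ne\emptyset$. Let $W^*$ be the largest part of the edge set induced by an optimal assignment. It is regular and has at least $\opt/\Lambda$ edges. We try all of the at most $N^2$ possible values of $D_A=d_A(W^*)$ and $D_B=d_B(W^*)$, and return the best result. Give each left group the price $D_A$ and each right group the price $D_B$.

The algorithm works in rounds. In each round, $X$ is the set of edges between groups that have not been used yet. If $X$ is empty, we stop. Otherwise we compute the list of Lemma~\ref{lem:assign}, choose the assignment with the largest ratio of value to total price of its groups, and mark those groups as used. The chosen assignments use disjoint groups. So their union is an assignment, and its value is at least the sum of their values.

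A group meets no more edges of $W^*$ than its price. Consider a round that starts when the used groups have total price below $|W^*|/2$. Then $W=W^*\cap X$ has at least $|W^*|/2$ edges. In its chain, by~\eqref{eq:proj},
\[
 N^{s^A_0}\ge\frac{|W_0|}{|\pi_A(W^*)|}\ge\frac{|W^*|/(2\Lambda^2)}{\Lambda|W^*|/D_A}=\frac{D_A}{2\Lambda^3},
\]
and likewise $N^{s^B_0}\ge D_B/(2\Lambda^3)$. By Lemma~\ref{lem:assign}, the assignment chosen in this round satisfies
\[
 \frac{z}{D_Ag_A+D_Bg_B}\ge N^{-c_2-6\eps}.
\]
Such rounds continue until the total price reaches $|W^*|/2$. The output therefore has value at least $N^{-c_2-6\eps}|W^*|/2\ge N^{-1/(2+\sqrt3)-8\eps}\cdot\opt$.
\end{proof}

\section{Approximation for Nonnegative Tensors}

In this section $N=n$ and $X\subseteq[n]^d$. We use $r=d+1$ maps: the coordinates $\pi_1,\dots,\pi_d$ and a constant map. Let $y_i=1/p_i\in[0,1]$, and for nonempty $L\subseteq X$ define
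\[
 \phi(L)=|L|\prod_{i=1}^d|\pi_i(L)|^{-y_i}.
\]

\begin{lemma}\label{lem:product}
For every nonempty $W\subseteq X$, some $L\in\F$ has $\phi(L)\ge n^{-O(\eps)}\phi(W)$. The hidden constant depends only on $d$.
\end{lemma}
\begin{proof}
Take the chain for $W$, and let a bar denote the average over the levels $0,\dots,J$. Any sequence with $u_J=0$ satisfies $\sum_{k\ge1}\lambda_k(u_{k-1}-u_k)=\bar u$. So~\eqref{eq:degree} gives $s^i_0\le\bar\delta^i+\eps$. For the constant map this reads $w_0\le\bar\ell+\eps$, and~\eqref{eq:size} gives $w_0\ge\bar\ell-\eps$.

Let $\kappa=1-\sum_iy_i$. We have $\phi(W)\le\Lambda^2\phi(W_0)$. Applying~\eqref{eq:proj} first to $W_0$ and then to each $L_k$, we get
\[
 \lg\phi(W)\le\kappa w_0+\sum_{i=1}^dy_is^i_0+o(1)
 \le\kappa\bar\ell+\sum_{i=1}^dy_i\bar\delta^i+O(\eps)
 \le\frac1{J+1}\sum_{k=0}^J\lg\phi(L_k)+O(\eps).
\]
Some $L_k$ is at least as good as the average.
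\end{proof}

\subsection{Proof of Theorem~\ref{thm:tensor}}

\begin{proof}
Assume $T\ne0$ and scale it so that its largest entry is $1$. Then $\|T\|\ge1$. Let $u^1,\dots,u^d$ be optimal vectors. We may take them nonnegative, and their entries are at most $1$. In the sum
\[
 \|T\|=\sum_{x\in[n]^d}T_x\,u^1_{x_1}\cdots u^d_{x_d},
\]
the terms that have a factor below $n^{-d}/2$ contribute at most $1/2$ in total. Classify the other terms by rounding each of their $d+1$ factors down to a power of two. Some class $W$ contributes $\Omega(\|T\|/\log^{d+1}n)$. Let $\beta,\beta_1,\dots,\beta_d$ be its rounded factors. Since $\|u^i\|_{p_i}\le1$, we have $\beta_i\le|\pi_i(W)|^{-y_i}$. Hence
\[
 \|T\|=O(\log^{d+1}n)\cdot\beta\,\phi(W).
\]

The algorithm tries the $O(\log n)$ possible values of $\beta$, and for each computes $\F$ for $X=\{x:\beta\le T_x<2\beta\}$. For every $L\in\F$ it evaluates $T$ on the normalized indicator vectors of $\pi_1(L),\dots,\pi_d(L)$. As $T$ is nonnegative, the result is at least $\beta\,\phi(L)$. By Lemma~\ref{lem:product}, the best result is at least $n^{-O(\eps)}\|T\|$.

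The $p\to q$ norm of a matrix is the case $d=2$, with $p_2=p$ and $p_1$ the conjugate exponent of $q$. Finally, a degree-$d$ form $F$ with nonnegative coefficients can be written as $F(u)=T(u,\dots,u)$ with $T$ nonnegative. With all $p_i=2$, its maximum on the sphere is at most $\|T\|$. If $v^1,\dots,v^d$ are the nonnegative unit vectors found above, then $v=(v^1+\dots+v^d)/d$ has $\|v\|_2\le1$ and $F(v)\ge T(v^1,\dots,v^d)/d^d$. Scaling $v$ up to unit length does not decrease $F(v)$.
\end{proof}

\end{document}
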